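\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\newenvironment{demo}[1]{\par\smallskip\noindent{\bf #1.}}{\par\smallskip}
\numberwithin{equation}{subsection}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cM{\mathcal{M}}
\def\fg{\mathfrak{g}}
\def\fk{\mathfrak{k}}
\def\fm{\mathfrak{m}}
\def\si{\sigma}
\def\al{\alpha}
\def\ep{\epsilon}
\def\cq{{/\!\!/}}
\let\on=\operatorname

\title[Puiseux's theorem without genericity]
{Puiseux's theorem without genericity and\\ optimal lifting of curves over invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be an arbitrary rational representation of a complex reductive group $G$, with invariants generated in degrees at most $d$. Let $e\le d$ be the largest order of a root of unity that fixes a nonzero point of the cone $V\cq G$. We prove that every $C^{d-1,1}$ curve in $V\cq G$ has an absolutely continuous lift by minimal vectors whose derivative lies in weak $L^{e/(e-1)}$. No genericity is assumed, the bound is uniform, and the exponent is optimal for each representation. Equivalently, the curve has a Lipschitz lift after a change of parameter which is no flatter than $t\mapsto t^e$. For generic smooth curves, we show that one power substitution, depending only on the representation, produces smooth local lifts. Mappings in several variables have lifts of bounded variation.
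\end{abstract}

\keywords{Puiseux's theorem, reductive groups, invariants, minimal vectors, absolutely continuous lifting, weak Lebesgue spaces}
\maketitle

\section{Introduction}

Consider a complex reductive group $G$ acting on a finite dimensional vector space $V$ through a rational representation $\rho$. A minimal system $\si=(\si_1,\dots,\si_n)$ of homogeneous generators of $\C[V]^G$, of degrees $d_1,\dots,d_n$, realizes $V\cq G$ as the variety $X=\si(V)\subseteq\C^n$. By a \emph{lift} of a curve $c$ in $X$ we mean a curve $\bar c$ in $V$ which runs through closed orbits and satisfies $\si\circ\bar c=c$. We want to know how regular $\bar c$ can be made when $c$ is smooth.

Losik, Michor, and Rainer \cite[3.3]{LMR} proved the following version of Puiseux's theorem. If $c$ is smooth and \emph{normally nonflat} at $t_0$, a genericity condition recalled in \ref{gen}, then $c(t_0\pm(t-t_0)^N)$ has a smooth local lift for some $N$ depending on $c$ and $t_0$. They deduced that generic smooth curves have locally absolutely continuous lifts \cite[5.4]{LMR}, and asked whether genericity is needed for this.

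For the symmetric group $\on{S}_d$ on $\C^d$, lifting means choosing the roots of a curve of monic polynomials of degree $d$. Here Parusi\'nski and Rainer removed the genericity assumption \cite{PR16}. Building on the work of Ghisi and Gobbino on radicals \cite{GG}, they then showed that $C^{d-1,1}$ coefficients give roots in $W^{1,q}$ for all $q<d/(d-1)$ \cite{PR18}. In \cite{PR21} they obtained the same conclusion, with $d=\max d_j$, for finite groups, for polar representations, and for curves in the image of the stable locus. To our knowledge these are the strongest earlier results. They leave open the case of a general reductive representation. They also leave open, even for polynomials, whether the derivative lies in weak $L^{d/(d-1)}$; see \cite[Open Problem 2]{PR18} and \cite[Question 1.3]{PR21}.

Our main result (theorem \ref{main}) settles both problems and finds the exact exponent for each representation. That exponent is governed not by $d$ but by
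\[
e=\max_{x\in X\setminus\{0\}}\gcd\{d_j: x_j\ne0\}\le d .
\]
We prove that, for every $\rho$, every $C^{d-1,1}$ curve $c:[0,1]\to X$ has an absolutely continuous lift such that
\[
\int_E|\bar c'|\le C(\rho)\,\max_j\|c_j\|_{C^{d-1,1}}^{1/d_j}\;|E|^{1/e}
\quad\text{for all measurable } E\subseteq[0,1].
\]
This says that $\bar c'$ lies in weak $L^{e/(e-1)}$. For finite $G$ all continuous lifts satisfy the estimate. Unless $X$ is a point, there is a polynomial curve for which it cannot be improved (theorem \ref{sharp}). The number $e$ can be much smaller than $d$; see \ref{numbers}.

As in \cite{AKLM}, \cite{LMR}, and \cite{PR21}, we argue by induction over slice representations. Two further ingredients are needed. In section \ref{secmin} we show that the minimal vectors of a slice are carried to minimal vectors of $V$ by group elements close to the identity. This overcomes the noncompactness of $G$. In section \ref{secest} we show that a rescaled curve is nearly constant on all but boundedly many scales. The contributions of the slices then form geometric series, and nothing is lost at the critical exponent. The lifts are constructed in section \ref{secAC}.

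Section \ref{secP} returns to Puiseux's theorem. Every $C^{d-1,1}$ curve has a Lipschitz lift after a change of parameter no flatter than $t^e$ (theorem \ref{puiseux}). Without genericity, no change of parameter yields $C^1$ lifts in general. For generic curves, the integer $N$ of \cite{LMR} can be chosen to depend on $\rho$ alone (theorem \ref{uniform}). In section \ref{secBV} we construct lifts of bounded variation in several variables. Such lifts were known for quasianalytic mappings \cite{R12} and for roots of polynomials \cite{PR20}, and were expected for finite groups in \cite[Section 1.2]{PR21}.

We do not determine the least universal $N$, nor the least order of differentiability required by an individual representation with $e<d$.

\section{Preliminaries}

\subsection{The setting}
We keep the notation above; $G$ need not be connected. For $\lambda\in\C$ and $x\in\C^n$ put
\[
\lambda\cdot x=(\lambda^{d_1}x_1,\dots,\lambda^{d_n}x_n),\qquad \nu(x)=\max_j|x_j|^{1/d_j}.
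\]
The set $X$ is closed and stable under this action, and $\nu(\lambda\cdot x)=|\lambda|\nu(x)$. Lebesgue measure is written $|E|$. The letter $C$ denotes varying positive constants which do not depend on the curve under consideration.

\subsection{Minimal vectors}\label{KN}
Cf.\ \cite{KN} and \cite{S89}. Fix a maximal compact subgroup $K\subseteq G$ and a $K$-invariant Hermitian product on $V$. The set of \emph{minimal vectors} is the closed cone
\[
\cM=\{w\in V:\langle \xi.w,w\rangle=0\text{ for all }\xi\in\fg\}.
\]
By the Kempf--Ness theorem, $\cM_x:=\cM\cap\si^{-1}(x)$ is a single $K$-orbit for each $x\in X$. It lies in the unique closed $G$-orbit of $\si^{-1}(x)$ and consists of the shortest vectors of that fiber. For $v\in\cM$ the group $G_v$ is the complexification of $K_v$.

Since $\cM_0=\{0\}$, homogeneity gives $C^{-1}|w|\le\nu(\si(w))\le C|w|$ on $\cM$. So $\si|_\cM$ is proper, and
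\[
\delta(x,x'):=\on{dist}(\cM_x,\cM_{x'})
\]
is a metric which induces the usual topology of $X$. Each point of $\cM_x$ has distance exactly $\delta(x,x')$ from $\cM_{x'}$. If $G$ is finite, then $\cM=V$.

\subsection{Slices and strata}\label{slice}
Cf.\ \cite{Luna} and \cite[Section 5]{S80}. Let $v\in\cM$, $H=G_v$, and $N_v=(\fg.v)^\perp$. Let $\rho_v$ be the representation of $H$ on $N_v$, with quotient mapping $\tau:N_v\to Y$. There is a polynomial mapping $\Phi:Y\to X$ with $\Phi(\tau(y))=\si(v+y)$. By Luna's slice theorem, $\Phi$ is a local analytic isomorphism at $0$. We extend its inverse to a holomorphic mapping $\Psi$ on a neighborhood of $\si(v)$ in $\C^n$. For small $y\in N_v$ we have $G_{v+y}=H_y$, and $G.(v+y)$ is closed if and only if $H.y$ is closed.

The isotropy classes of closed orbits divide $X$ into finitely many locally closed smooth strata. Near $\si(v)$, the stratum through $\si(v)$ consists of the points $\si(v+y)$ with $y\in N_v^H$ small.

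\subsection{Three numbers attached to a representation}\label{numbers}
Put
\[
d(\rho)=\max_j d_j,\qquad e(\rho)=\max_{x\in X\setminus\{0\}}\gcd\{d_j:x_j\neq0\},
\]
and $d(\rho)=e(\rho)=1$ if $X$ is a point. Let $\ell(\rho)$ be the greatest length of a chain $G=H_0\supsetneq\dots\supsetneq H_\ell$ of isotropy groups of points with closed orbits.

Thus $e(\rho)$ is the largest order of a root of unity $\zeta$ such that $\zeta\cdot x=x$ for some $x\in X\setminus\{0\}$. Since each fiber has only one closed orbit, this condition means that $g.v=\zeta v$ for some $g\in G$ and some $v$ with $\si(v)\ne0$. Here are some examples.
\begin{enumerate}
\item If $X=\C^n$, then $e(\rho)=d(\rho)$.
\item If $G$ is finite, $e(\rho)$ is the largest order of an eigenvalue of an element of $\rho(G)$. For the alternating group on $\C^k$, with $k\ge4$ even, $e(\rho)=k-1$ and $d(\rho)=k(k-1)/2$.
\item For $\on{GL}_k$ acting by conjugation on tuples $(A_1,\dots,A_m)$ of $k\times k$ matrices, $e(\rho)=k$. Indeed, if $gA_ig^{-1}=\zeta A_i$ for all $i$, then each $A_i$ maps the generalized $\lambda$-eigenspace of $g$ to the one for $\zeta\lambda$. If $\zeta$ has order greater than $k$, all words of length $k$ in the $A_i$ vanish, and so does $\si$. A cyclic permutation matrix realizes the order $k$.
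\end{enumerate}

\begin{lemma}\label{mono}
For $v\in\cM$ we have $d(\rho_v)\le d(\rho)$ and $e(\rho_v)\le e(\rho)$. If $v\notin V^G$, then $\ell(\rho_v)<\ell(\rho)$.
\end{lemma}

\begin{demo}{Proof}
The last assertion follows from \ref{slice}. For the others we may assume that $Y$ is not a point. Let $\mathfrak a\subseteq\C[N_v]^H$ be the maximal ideal of $0$. As $\Phi$ is a local isomorphism, the polynomials $\si_j(v+y)-\si_j(v)$ span $\mathfrak a/\mathfrak a^2$. Their homogeneous components therefore generate $\C[N_v]^H$, and they have degree at most $d(\rho)$.

Let $q=e(\rho_v)$. Choose $y\in N_v$ with $\tau(y)\ne0$ at which all homogeneous invariants of degree not divisible by $q$ vanish. Then $\si_j(v+\lambda y)=\sum_{i\le d_j}b_{ji}\lambda^i$, where $b_{ji}=0$ unless $q\mid i$. These polynomials are not all constant, because $\Phi$ is injective near $0$. So $\theta=\max\{i/d_j:b_{ji}\ne0\}$ lies in $(0,1]$, and
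\[
x=\lim_{\lambda\to+\infty}\lambda^{-\theta}\cdot\si(v+\lambda y)\in X\setminus\{0\}.
\]
If $x_j\neq0$, then $\theta d_j\in q\Z$. Hence $\theta\gcd\{d_j:x_j\ne0\}$ is a positive multiple of $q$, and $e(\rho)\ge q$.
\qed\end{demo}

Until the end of section \ref{secest} we fix integers $d\ge d(\rho)$ and $e\ge e(\rho)$. By the lemma they also serve for all slice representations. We define $p\in(1,\infty]$ by $1/p+1/e=1$.

\subsection{Function spaces}\label{spaces}
A curve on a compact interval is $C^{d-1,1}$ if its derivative of order $d-1$ is Lipschitz. We put
\[
\|c\|=\max_{j,\ 0\le i\le d}\|c_j^{(i)}\|_{L^\infty},\qquad
\|c\|_*=\max_{j,\ 1\le i\le d}\|c_j^{(i)}\|_{L^\infty}.
\]
Suppose that $\|c\|\le B$ and that $\Psi$ is holomorphic near a fixed compact set containing the image of $c$. Then the chain rule gives $\|\Psi\circ c\|\le C$ and $\|\Psi\circ c\|_*\le C\|c\|_*$, with $C$ depending on $B$.

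The weak $L^p$ quasinorm of a measurable $f:J\to[0,\infty]$ is
\[
[f]_J=\sup_{\lambda>0}\lambda\,|\{t\in J:f(t)>\lambda\}|^{1/p}.
\]
For $p=\infty$ it is the essential supremum. We have $[f+g]_J\le2[f]_J+2[g]_J$ and, for countable unions and measurable $E\subseteq J$,
\begin{equation}\label{weak}
[f]_{\bigcup J_k}\le\Big(\sum_k[f]_{J_k}^p\Big)^{1/p}\le\sum_k[f]_{J_k},
\qquad \int_Ef\le e\,[f]_J\,|E|^{1/e}.
\end{equation}
The middle term is a supremum if $p=\infty$. Conversely, if $\int_Ef\le C|E|^{1/e}$ for all $E\subseteq J$, then $[f]_J\le C$.

\subsection{The speed of a curve}\label{speed}
Let $c$ be a Lipschitz curve in $X$. Where $c'(t)$ exists, choose $w\in\cM_{c(t)}$ and put
\[
s_c(t)=\inf\{|\dot w|:\dot w\in V,\ D\si(w)\dot w=c'(t)\}\in[0,\infty].
\]
This depends neither on $w$ nor on the choice of generators. It is a lower semicontinuous function of $(c(t),c'(t))$, hence measurable. For a positive $C^1$ function $\lambda$, testing with the vector $\lambda'w+\lambda\dot w$ at $\lambda w$ gives
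\begin{equation}\label{product}
s_{\lambda\cdot c}\le C|\lambda'|\,\nu(c)+\lambda\, s_c.
\end{equation}
For constants $r,h>0$ and $\tilde c(t)=r^{-1}\cdot c(a+ht)$ we have $s_c(a+ht)=rh^{-1}s_{\tilde c}(t)$, so
\begin{equation}\label{scale}
[s_c]_{[a,a+h]}=r\,h^{-1/e}\,[s_{\tilde c}]_{[0,1]}.
\end{equation}
Finally, let $V'=(V^G)^\perp$. After a polynomial change of generators, $X=V^G\times V'\cq G$, and a curve $c=(c^0,c^1)$ satisfies
\begin{equation}\label{fix}
s_c\le|(c^0)'|+s_{c^1}.
\end{equation}
Passing from $V$ to $V'$ increases none of the numbers in \ref{numbers}.

\section{Minimal vectors and slices}\label{secmin}

If $y\in N_v$ is minimal for $G_v$, then $v+y$ need not be minimal for $G$. We show that a small element of $G$ corrects this. The induction requires perturbations of the function $\phi_0(w)=|w|^2$.

\subsection{Reduction of potentials}\label{red}
A \emph{potential} is a $K$-invariant real $C^2$ function $\phi$ on a $K$-invariant open subset of $V$. We call $w$ \emph{$\phi$-critical} if $D\phi(w)$ vanishes on $\fg.w$. The $\phi_0$-critical vectors are the minimal ones.

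Fix $v\in\cM$, let $H=G_v$, and let $\fm$ be a $K_v$-invariant complement of $i\fk_v$ in $i\fk$. For small $(\xi,y)\in\fm\times N_v$ put $F_\phi(\xi,y)=\phi(\exp(\xi).(v+y))$. The elements of $\fm$ act by Hermitian operators, $v$ is minimal, and $y\perp\fg.v$. Hence
\[
F_{\phi_0}(\xi,y)=|v|^2+2|\xi.v|^2+|y|^2+O(|(\xi,y)|^3).
\]
The mapping $\xi\mapsto\xi.v$ is injective on $\fm$. So there are $K_v$-invariant balls $U_1\subseteq\fm$ and $U_2\subseteq N_v$ about $0$ with the following property. For every potential $\phi$ which is $C^2$-close to $\phi_0$ near $K.v$, and every $y\in U_2$, the function $F_\phi(\cdot,y)$ has positive definite Hessian on $U_1$ and exactly one critical point $\Xi_\phi(y)\in U_1$. The mapping $\Xi_\phi$ is $C^1$ and $K_v$-equivariant, and $\Xi_{\phi_0}(y)=O(|y|^2)$.

Put $\hat\phi(y)=F_\phi(\Xi_\phi(y),y)$. With the derivatives of $F=F_\phi$ taken at $(\Xi_\phi(y),y)$, we have
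\[
D\hat\phi(y)=F_y,\qquad D^2\hat\phi(y)=F_{yy}-F_{y\xi}F_{\xi\xi}^{-1}F_{\xi y}.
\]
So $\hat\phi$ is a potential for $\rho_v$, and
\begin{equation}\label{conv}
\Xi_\phi(y)\to0,\quad D^2\hat\phi(y)\to D^2(\phi_0|_{N_v})
\qquad\text{as }\phi\to\phi_0\text{ in }C^2\text{ and }y\to0.
\end{equation}

The mapping $K\times\fm\times H\to G$, $(\kappa,\xi,h)\mapsto\kappa\exp(\xi)h$, is a submersion at $(1,\xi,1)$ for small $\xi$. It pulls $g\mapsto\phi(g.(v+y))$ back to $F_\phi(\xi,h.y)$. Therefore, for small $(\xi,y)$,
\begin{equation}\label{crit}
\exp(\xi).(v+y)\text{ is $\phi$-critical}\iff
\xi=\Xi_\phi(y)\text{ and $y$ is $\hat\phi$-critical.}
\end{equation}

\begin{lemma}\label{potentials}
Let $w_k\in V$, and let $\phi_k,\psi_k$ be potentials defined near the ball $B_k=\{|w|\le2|w_k|\}$. Assume that $w_k$ is $\phi_k$-critical and that
\[
\sup_{B_k}\big(|D^2\phi_k-D^2\phi_0|+|D^2\psi_k-D^2\phi_0|\big)\to0.
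\]
Then there are $g_k\to1$ in $G$ such that $g_k.w_k$ is $\psi_k$-critical for large $k$.
\end{lemma}

\begin{demo}{Proof}
We use induction on $\ell(\rho)$. The hypotheses pass to subsequences, so it suffices to find the $g_k$ along some subsequence. Write $w_k=w_k^0+w_k'\in V^G\oplus V'$. If $w_k'=0$ infinitely often, take $g_k=1$. Otherwise replace $V$ by $V'$, $w_k$ by $w_k'/|w_k'|$, and $\phi_k$ by
\[
w\mapsto|w_k'|^{-2}\big(\phi_k(w_k^0+|w_k'|w)-\phi_k(w_k^0)\big),
\]
and treat $\psi_k$ likewise. The new potentials have zero gradient at $0$, since $K$ fixes no nonzero vector of $V'$. So they tend to $\phi_0$ in $C^2$ on the ball of radius $2$. Along a subsequence, $w_k\to v$ with $v\in\cM$ and $|v|=1$. In particular $\ell(\rho_v)<\ell(\rho)$.

The mapping $K\times\fm\times N_v\to V$, $(\kappa,\xi,y)\mapsto\kappa\exp(\xi).(v+y)$, is a submersion at $(1,0,0)$. Hence $w_k=\kappa_k\exp(\xi_k).(v+y_k)$ with $(\kappa_k,\xi_k,y_k)\to(1,0,0)$. By \eqref{crit}, $y_k$ is $\hat\phi_k$-critical. By \eqref{conv}, the induction hypothesis applies to $y_k,\hat\phi_k,\hat\psi_k$. It gives $h_k\to1$ in $H$ such that $h_k.y_k$ is $\hat\psi_k$-critical. Then
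\[
g_k=\exp(\Xi_{\psi_k}(h_k.y_k))\,h_k\exp(-\xi_k)\,\kappa_k^{-1}
\]
has the required properties, by \eqref{conv} and \eqref{crit}.
\qed\end{demo}

\begin{corollary}\label{compare}
Let $v\in\cM$. Every Lipschitz curve $b$ in a sufficiently small neighborhood of $0$ in $Y=N_v\cq G_v$ satisfies $s_{\Phi\circ b}\le2s_b$ almost everywhere.
\end{corollary}

\begin{demo}{Proof}
Let $y_k\to0$ be minimal vectors of $\rho_v$. Lemma \ref{potentials}, applied to $\rho_v$ with the potentials $|y|^2$ and $\hat\phi_0$, gives $h_k\to1$ such that $h_k.y_k$ is $\hat\phi_0$-critical. By \eqref{crit}, $\exp(\Xi_{\phi_0}(h_k.y_k))h_k.(v+y_k)\in\cM$. As the sequence was arbitrary, each sufficiently small minimal $y\in N_v$ admits $g\in G$ with $g.(v+y)\in\cM$ and operator norm $\|\rho(g)\|\le2$. If $\tau(y)=b(t)$ and $D\tau(y)\dot y=b'(t)$, then
\[
D\si(g.(v+y))(g.\dot y)=D\si(v+y)\dot y=(\Phi\circ b)'(t).
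\]
So $s_{\Phi\circ b}(t)\le2|\dot y|$.
\qed\end{demo}

\begin{lemma}\label{length}
Every Lipschitz curve $c:[a,b]\to X$ satisfies $\delta(c(a),c(b))\le\int_a^bs_c$.
\end{lemma}

\begin{demo}{Proof}
Let $S$ be a stratum, $x\in S$, and $v\in\cM_x$. Let $\on{pr}:V\to N_v^H$ be the orthogonal projection. Its restriction to $N_v$ is $H$-invariant. So by \ref{slice} there is a holomorphic mapping $\Pi$ from a neighborhood of $x$ in $\C^n$ to $N_v^H$ with $\Pi(\si(v+y))=\on{pr}y$ for small $y\in N_v$. We have $D\Pi(x)D\si(v)=\on{pr}$ on all of $V$, since both sides vanish on $\fg.v$. Put
\[
\beta=\exp(\Xi_{\phi_0}\circ\Pi).(v+\Pi).
\]
This mapping is $C^1$ near $x$, and $D\beta(x)=D\Pi(x)$. Vectors fixed by $H$ are critical for every potential on $N_v$. So \eqref{crit} gives $\beta(x')\in\cM_{x'}$ for $x'\in S$ near $x$.

Consider the continuous function $f(t)=\delta(c(a),c(t))$ and the Borel set $T_S=c^{-1}(S)$. If $c(t)=x$, then
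\[
|f(t_1)-f(t_2)|\le|\beta(c(t_1))-\beta(c(t_2))|\quad\text{for }t_1,t_2\in T_S\text{ near }t.
\]
Moreover $|(\beta\circ c)'(t)|=|D\Pi(x)c'(t)|\le s_c(t)$ if $c'(t)$ exists. Hence $T_S$ is a countable disjoint union of Borel sets $T$ on each of which $f$ is Lipschitz, and any Lipschitz extension of $f|_T$ has derivative bounded by $s_c$ almost everywhere on $T$. It follows that $|f(T)|\le\int_Ts_c$. Summing over all $T$ and $S$ gives $f(b)\le|f([a,b])|\le\int_a^bs_c$.
\qed\end{demo}

\section{An estimate for the speed}\label{secest}

\subsection{Normalized curves}\label{norm}
In \ref{norm}--\ref{newton} we assume $V^G=\{0\}$ and $X\neq\{0\}$, so that $2\le d_j\le d$. A $C^{d-1,1}$ curve $c:[0,1]\to X$ is \emph{normalized} if
\[
2<\max_{[0,1]}\nu(c)\le4\qquad\text{and}\qquad
\|c_j^{(i)}\|_{L^\infty}\le1\quad\text{for }d_j\le i\le d.
\]
Interpolation gives $\|c\|\le C$. For $z\in[0,1]$ let $P_{z,j}(t)=\sum_{i<d}a_{ji}(t-z)^i$ be the Taylor polynomial of $c_j$ at $z$, and put
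\[
R_z(u)=\max_{j,\ 0\le i<d}\big(|a_{ji}|u^i\big)^{1/d_j},\qquad 0\le u\le1.
\]
This function is nondecreasing, and $R_z(u)\le CR_z(u/2)\le C$. Choose $j$ with $\max|c_j|>2^{d_j}$. Taylor's formula of order $d_j$ gives $\sum_{i<d_j}|a_{ji}|>2^{d_j}-1\ge d_j$. So $|a_{ji}|\ge1$ for some $i<d_j$, whence $R_z(u)\ge u^{1-1/d}$. In particular
\begin{equation}\label{rem}
u^d\le u\,R_z(u)^{d_j}\qquad\text{for all }j.
\end{equation}

The first lemma says that boundedly many centers $z$ suffice to rule out cancellation in the Taylor expansion.

\begin{lemma}\label{centers}
Let $c$ be normalized. There is a nonempty set $Z\subseteq[0,1]$ of at most $C$ points such that
\[
R_z(|t-z|)\le C\,\nu(c(t))
\]
whenever $t\in[0,1]$ and $z$ is a point of $Z$ nearest to $t$.
\end{lemma}

\begin{demo}{Proof}
Write $r(t)=\nu(c(t))$ and $I_t=[0,1]\cap[t-r(t),t+r(t)]$. Choose $j$ with $\max|c_j|>2^m$, where $m=d_j\ge2$. Suppose that $I_{t_1},\dots,I_{t_m}$ are pairwise disjoint. Then $r(t_k)<|t_k-t_l|\le1$ for $l\ne k$, so
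\[
|c_j(t_k)|\le r(t_k)^m\le\prod_{l\neq k}|t_k-t_l|.
\]
The Lagrange polynomial of $c_j$ with these nodes is therefore bounded by $m$ on $[0,1]$. The interpolation error is at most $1$, since $|c_j^{(m)}|\le1$. This gives $|c_j|\le m+1<2^m$, a contradiction.

So no $m$ of the intervals $I_t$ are pairwise disjoint. By Gallai's theorem on intervals, some set $Z_0\subseteq[0,1]$ of at most $m-1$ points meets all of them. (For a finite family, take the least right endpoint, discard the intervals containing it, and repeat. The general case follows by compactness of $[0,1]^{m-1}$.) Thus $\Delta(t):=\on{dist}(t,Z_0)\le r(t)$, and $\Delta(t)^d\le r(t)^{d_j}$ for all $j$.

For each complex root of each nonzero polynomial $P_{z_0,j}$, where $z_0\in Z_0$ and $1\le j\le n$, add the nearest point of $[0,1]$ to $Z_0$. Call the resulting set $Z$.

Fix $t$ and $j$. Let $z\in Z$ and $z_0\in Z_0$ be nearest to $t$, and put $u=|t-z|\le\Delta(t)$ and $P=P_{z_0,j}$. For $0\le i<d$, Taylor's formula gives
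\[
u^i|c_j^{(i)}(t)-P^{(i)}(t)|\le\Delta(t)^d\le r(t)^{d_j}.
\]
In particular $|P(t)|\le2r(t)^{d_j}$. Either $P=0$ or all roots of $P$ have distance at least $u$ from $t$, so $u^i|P^{(i)}(t)|\le C|P(t)|$. Hence $u^i|c_j^{(i)}(t)|\le Cr(t)^{d_j}$ for $0\le i<d$. Expanding at $t$, we obtain
\[
u^i|c_j^{(i)}(z)|\le\sum_{k=i}^{d-1}u^k|c_j^{(k)}(t)|+u^d\le Cr(t)^{d_j},
\]
which is the assertion.
\qed\end{demo}

\subsection{The Newton polygon}\label{polygon}
Fix a normalized $c$ and $z\in[0,1]$, and write $R=R_z$. Since $\log R$ is a convex piecewise linear function of $\log u$, the interval $(0,1]$ splits into at most $nd$ \emph{pieces} $(u_1,u_2]$ on which $R(u)$ is a constant multiple of $u^\al$. The exponents have the form $\al=i/d_j$ and increase from left to right. For $u$ in such a piece put
\[
\omega(u)=\max\{u_1/u,\ u/u_2\}^{1/d}
\]
and, provided that $z\pm u\in[0,1]$,
\[
c_u^\pm(t)=(R(u)\,t^\al)^{-1}\cdot c(z\pm ut)\in X,\qquad\tfrac12\le t\le1.
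\]
Let $u_0\in[0,1]$ be the largest number with $R(u_0)=R(0)$.

\begin{lemma}\label{newton}
In the situation of \ref{polygon} we have:
\begin{enumerate}
\item $\|c_u^\pm\|\le C$ and $\|c_u^\pm\|_*\le C\omega(u)$.
\item $R(u)\le Cu^{1/e}$ for $u_0\le u\le1$.
\end{enumerate}
\end{lemma}

\begin{demo}{Proof}
(1) The $j$-th component of $c_u^\pm(t)$ is
\[
\sum_{i<d}\frac{a_{ji}(\pm u)^i}{R(u)^{d_j}}\,t^{i-\al d_j}
+\frac{(c_j-P_{z,j})(z\pm ut)}{R(u)^{d_j}\,t^{\al d_j}}.
\]
By \eqref{rem}, the last term and its $t$-derivatives up to order $d$ are bounded by $Cu^dR(u)^{-d_j}\le Cu\le C\omega(u)$. On the piece $(u_1,u_2]$, the function $|a_{ji}|u^iR(u)^{-d_j}$ is a constant multiple of $u^{i-\al d_j}$ and is at most $1$. If $i\ne\al d_j$, then $|i-\al d_j|\ge1/d$, so this function is at most $\omega(u)$. The terms with $i=\al d_j$ are constant in $t$, and one of them has modulus $1$. They form a point $x\in\C^n$ such that
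\begin{equation}\label{near}
\|c_u^\pm-x\|\le C\omega(u),\qquad\nu(x)=1,\qquad x_j=0\text{ unless }\al d_j\in\Z.
\end{equation}
This proves (1).

(2) Consider a piece with $0<\al<1/e$. The denominator of $\al$ exceeds $e$. So the point $x$ in \eqref{near} lies in
\[
\Gamma=\{x\in\C^n:\nu(x)=1,\ \gcd\{d_j:x_j\ne0\}>e\}.
\]
This set is compact, and it is disjoint from the closed set $X$ because $e\ge e(\rho)$. For $u\le1/2$ at least one of the curves $c_u^\pm$ is defined. Hence \eqref{near} gives $\omega(u)\ge1/C$ for all $u\le1/2$ in the piece. This excludes $u_1=0$. If $u_2\ge4u_1$, we may take $u=\sqrt{u_1u_2}$. In either case $u_2/u_1\le C$.

So $R(u)u^{-1/e}$ varies by a bounded factor on each piece with $0<\al<1/e$. It is nondecreasing on each piece with $\al\ge1/e$. The only possible piece with $\al=0$ is $(0,u_0]$. Therefore $R(u)\le CR(1)u^{1/e}\le Cu^{1/e}$ for $u\ge u_0$.
\qed\end{demo}

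\begin{theorem}\label{estimate}
Let $\rho$ be arbitrary. For each $B\ge1$ there is a constant $C=C(\rho,d,e,B)$ such that every $C^{d-1,1}$ curve $c:[0,1]\to X$ with $\|c\|\le B$ satisfies
\[
[s_c]_{[0,1]}\le C\,\|c\|_*^{1/d}.
\]
\end{theorem}

\begin{demo}{Proof}
We use induction on $\ell(\rho)$. By \ref{spaces} and \eqref{fix} we may assume $V^G=\{0\}$. If $X=\{0\}$, then $s_c=0$; this covers the case $\ell(\rho)=0$. Let $X\ne\{0\}$.

\smallskip
(1) \emph{The assertion holds for curves which also satisfy $\nu(c)\ge1/B$ on $[0,1]$.}
These curves lie in a fixed compact subset of $X\setminus\{0\}$. Cover it by finitely many open balls centered at points $\si(v)$, $v\in\cM\setminus\{0\}$. We take them so small that $\Psi$ is holomorphic near the closed ball and corollary \ref{compare} applies. Since $|c_j'|\le B$, we can divide $[0,1]$ into a fixed number of equal intervals, each of which is mapped into one ball. On such an interval, $b=\Psi\circ c$ satisfies $\|b\|\le C$, $\|b\|_*\le C\|c\|_*$, and $s_c\le2s_b$. By lemma \ref{mono} and \eqref{scale}, the induction hypothesis for $\rho_v$ applies to $b$. Summing over the intervals proves the claim.

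\smallskip
(2) \emph{If $c$ is normalized, then $[s_c]_{[0,1]}\le C$.}
Take $Z$ from lemma \ref{centers}. Then $[0,1]$ is a union of at most $C$ intervals $[z,z+h]$ or $[z-h,z]$ on which $z$ is a nearest point of $Z$. We treat $[z,z+h]$, using the notation of \ref{polygon}; the other case is symmetric.

Suppose first that $u_0>0$, and put $r=\nu(c(z))=R(u_0)$. By \eqref{rem} and Taylor's formula,
\[
u_0^i\,|c_j^{(i)}(t)|\le Cr^{d_j}\qquad\text{for }|t-z|\le u_0,\ 0\le i\le d.
\]
So there is a constant $\ep\in(0,1/2]$, independent of $c$, such that $\nu(c)\ge r/2$ on $J_0=[0,1]\cap[z-\ep u_0,z+\ep u_0]$. We have $\ep u_0\le|J_0|\le u_0$. Step (1) applies to $r^{-1}\cdot c|_{J_0}$, reparameterized affinely by $[0,1]$. By \eqref{scale} and lemma \ref{newton}(2),
\[
[s_c]_{J_0}\le C\,R(u_0)\,u_0^{-1/e}\le C.
\]
If $u_0=0$, put $J_0=\{z\}$.

The rest of $[z,z+h]$ is covered by the disjoint intervals $J_u=(z+u/2,z+u]$, where $u$ runs through the set $U$ of those numbers $2^{-k}h$, $k\ge0$, which exceed $\ep u_0$. For $u\in U$ we have $R(u)\le Cu^{1/e}$, by lemma \ref{newton}(2) and since $R$ is constant on $[0,u_0]$. By lemma \ref{centers}, $\nu(c_u^+)\ge R(u/2)/(CR(u))\ge1/C$. So step (1) and lemma \ref{newton}(1) give
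\[
[s_{c_u^+}]_{[1/2,1]}\le C\,\omega(u)^{1/d}.
\]
Apply \eqref{product} to $c(z+ut)=(R(u)t^\al)\cdot c_u^+(t)$. For $1/2<t\le1$ this yields
\[
s_c(z+ut)\le C\,\frac{R(u)}{u}\big(1+s_{c_u^+}(t)\big)\le C(ut)^{-1/p}+Cg(z+ut),
\]
where $g$ is defined on $\bigcup_{u\in U}J_u$ by $g(z+ut)=u^{-1/p}s_{c_u^+}(t)$. The function $t\mapsto(t-z)^{-1/p}$ has weak $L^p$ quasinorm at most $1$ on $(z,z+h]$. By \eqref{weak},
\[
[g]_{\bigcup J_u}\le\sum_{u\in U}[s_{c_u^+}]_{[1/2,1]}\le C\sum_{u\in U}\omega(u)^{1/d}\le C,
\]
because each of the at most $nd$ pieces contributes at most two geometric series. This proves the claim.

\smallskip
(3) \emph{If $\|c\|\le1$, then $[s_c]_{[0,1]}\le C$.}
We use a Calder\'on--Zygmund stopping time. Call a closed dyadic interval $J\subseteq[0,1]$ \emph{large} if $\max_J\nu(c)>2|J|$. The interval $[0,1]$ is not large. The maximal large intervals have disjoint interiors and cover $\{c\neq0\}$. Almost everywhere on $\{c=0\}$ we have $c'=0$, hence $s_c=0$.

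Let $J=[a,a+h]$ be a maximal large interval. Its parent is not large, so the curve $t\mapsto h^{-1}\cdot c(a+ht)$ is normalized. By step (2) and \eqref{scale}, $[s_c]_J\le C|J|^{1/p}$. Since $\sum|J|\le1$, the claim follows from \eqref{weak}.

\smallskip
(4) \emph{The general case.}
Replacing $c$ by $B^{-1}\cdot c$, we may assume $\|c\|\le1$. Put $\eta=\|c\|_*^{1/d}\le1$ and $r=\nu(c(0))\le1$; we may assume $\eta>0$. If $r\le2\eta$, then $\|(3\eta)^{-1}\cdot c\|\le1$, and step (3) gives $[s_c]_{[0,1]}\le C\eta$. If $r>2\eta$, then $\tilde c=r^{-1}\cdot c$ satisfies $\|\tilde c\|_*\le(\eta/r)^d\le1/2$ and $\nu(\tilde c(0))=1$. Hence $\|\tilde c\|\le2$ and $\nu(\tilde c)\ge1/2$. Step (1) gives $[s_c]_{[0,1]}=r[s_{\tilde c}]_{[0,1]}\le C\eta$.
\qed\end{demo}

\section{Absolutely continuous lifts}\label{secAC}

From now on $d=d(\rho)$, $e=e(\rho)$, and $1/p+1/e=1$.

\begin{theorem}\label{main}
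Let $\rho$ be a rational representation of a complex reductive group. There is a constant $C=C(\rho)$ with the following property. Let $I$ be a compact interval, let $c:I\to X=V\cq G$ be $C^{d-1,1}$, and put
\[
A=\max_{j,\ 0\le i\le d}\big(|I|^i\,\|c_j^{(i)}\|_{L^\infty}\big)^{1/d_j}.
\]
\begin{enumerate}
\item For each $t_0\in I$ and $w_0\in\cM_{c(t_0)}$ there is an absolutely continuous lift $\bar c:I\to\cM$ with $\bar c(t_0)=w_0$ and
\begin{equation}\label{bound}
\int_E|\bar c'|\le C\,A\,\Big(\frac{|E|}{|I|}\Big)^{1/e}\quad\text{for all measurable }E\subseteq I.
\end{equation}
\item If $G$ is finite, every continuous lift of $c$ is absolutely continuous and satisfies \eqref{bound}.
\end{enumerate}
\end{theorem}

In particular $\bar c'$ lies in weak $L^p$, and $\bar c$ is $1/e$-H\"older and belongs to $W^{1,q}$ for all $q<p$. Since the initial point can be prescribed, the lifts can be continued from one interval to the next. So every smooth curve $\R\to X$ has a locally absolutely continuous lift.

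\begin{demo}{Proof}
We may assume $A>0$. Theorem \ref{estimate} and \eqref{scale} give $[s_c]_I\le CA|I|^{-1/e}$. By \eqref{weak} it suffices to show that the lifts in question satisfy
\begin{equation}\label{dom}
|\bar c(b)-\bar c(a)|\le\int_a^bs_c\qquad\text{for all }a<b\text{ in }I.
\end{equation}

(1) Take an increasing sequence of finite sets $T_k\subseteq I$ which contain $t_0$ and have dense union. Starting from $w_0$ and moving away from $t_0$, choose $\bar c_k(t)\in\cM_{c(t)}$ for $t\in T_k$ so that consecutive points realize the distance $\delta$. By lemma \ref{length}, $\bar c_k$ satisfies \eqref{dom} on $T_k$. A diagonal subsequence converges at each point of $\bigcup T_k$. The limit satisfies \eqref{dom}, so it extends continuously to $I$. The extension is a lift with values in the closed set $\cM$.

(2) Let $\bar c$ be a continuous lift and $t\in I$. For $t'$ near $t$, the point of the finite orbit $G.\bar c(t)$ nearest to $\bar c(t')$ is $\bar c(t)$. So $|\bar c(t')-\bar c(t)|=\delta(c(t'),c(t))$. Fix $a$. The set of $b\ge a$ for which \eqref{dom} holds is closed and contains $a$. By lemma \ref{length}, it contains a right neighborhood in $I$ of each of its points. Hence it contains all $b\ge a$ in $I$.
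\qed\end{demo}

\begin{theorem}\label{sharp}
Assume that $X$ is not a point.
\begin{enumerate}
\item There are a polynomial curve $c:[0,1]\to X$ and $\gamma>0$ such that every lift satisfies $|\bar c(t)-\bar c(0)|\ge\gamma t^{1/e}$. So the exponent in \eqref{bound} cannot be increased. If $e\ge2$, no lift of $c$ lies in $W^{1,p}$.
\item If $e=d$, there is a curve in $X$ which is $C^{d-1,\theta}$ for all $\theta<1$ and has no lift of bounded variation.
\end{enumerate}
\end{theorem}

\begin{demo}{Proof}
Choose $x\in X\setminus\{0\}$ with $\gcd\{d_j:x_j\ne0\}=e$, and let $\gamma$ be the length of the vectors in $\cM_x$. By \ref{KN}, every vector over $\lambda\cdot x$ has length at least $\gamma|\lambda|$. The only closed orbit over $0$ is $\{0\}$.

(1) Take $c(t)=t^{1/e}\cdot x$, which is polynomial in $t$. If $e\ge2$ and $\bar c\in W^{1,p}$, H\"older's inequality would give $|\bar c(t)|=o(t^{1/e})$.

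(2) The construction is modeled on \cite[Example 4.4]{GG}. Let $\chi\ge0$ be smooth, with support in $(0,1)$ and maximum $1$. Choose disjoint intervals $(t_k,t_k+h_k)\subseteq[0,1]$ with $h_k$ proportional to $k^{-1}\log^{-2}(k+1)$. The function $f(t)=\sum_{k\ge1}k^{-d}\chi((t-t_k)/h_k)$ is $C^{d-1,\theta}$ for all $\theta<1$. So is the curve $c=f^{1/d}\cdot x=(fx_1,\dots,fx_n)$. Each of its lifts has variation at least $\gamma\sum1/k=\infty$.
\qed\end{demo}

\begin{remark}
If $e<d$, fewer derivatives may suffice for absolute continuity. For the alternating group on $\C^k$, theorem \ref{main}(2) applied to $\on{S}_k$ shows that $C^{k-1,1}$ is enough.
\end{remark}

\section{Two versions of Puiseux's theorem}\label{secP}

The substitution $\varphi(t)=t^e$ on $[0,1]$ satisfies $|E|^e\le|\varphi(E)|\le e|E|$. Changes of parameter with this behavior suffice for all curves, generic or not.

\begin{theorem}\label{puiseux}
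Let $c:[0,1]\to X$ be $C^{d-1,1}$, and let $A$ be as in theorem \ref{main}. There is an increasing homeomorphism $\varphi$ of $[0,1]$ with
\[
C^{-1}|E|^e\le|\varphi(E)|\le C|E|\quad\text{for all Borel sets }E\subseteq[0,1]
\]
such that $c\circ\varphi$ has a lift with Lipschitz constant at most $CA$. Here $C=C(\rho)$. The exponent $e$ cannot be lowered.
\end{theorem}

\begin{demo}{Proof}
We use the standard reparameterization by arc length, which was applied to roots of polynomials in \cite{PR26}. Assume $A>0$, take $\bar c$ from theorem \ref{main}, and put $L(t)=t+A^{-1}\int_0^t|\bar c'|$. By \eqref{bound}, $|E|\le|L(E)|\le C|E|^{1/e}$. In particular $1\le L(1)\le C$. Then $\varphi(t)=L^{-1}(L(1)t)$ has the stated properties, and $\bar c\circ\varphi$ has Lipschitz constant at most $AL(1)$. For the curve in theorem \ref{sharp}(1), a Lipschitz lift of $c\circ\varphi$ forces $\varphi(t)=O(t^e)$.
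\qed\end{demo}

\begin{remark}
Lipschitz cannot be replaced by $C^1$, even if $c$ is smooth and $\varphi$ is allowed to be any surjection of $[0,1]$. Let $\Z/2$ act on $\C^2$ with $\si(x,y)=(x,y^2)$. Let $F\subseteq[0,1]$ be a Cantor set of positive measure. By summing small bump functions we find a smooth real $f$ with a simple zero in each gap of $F$. Put $c(t)=(t,f(t))$. If $(\varphi,y)$ is a $C^1$ lift of $c\circ\varphi$, then $2yy'=(f'\circ\varphi)\varphi'$. So all simple zeros of $f$ are critical values of $\varphi$. The set of critical values is compact, and hence it contains $F$. This contradicts Sard's theorem for $C^1$ functions of one variable.
\end{remark}

\subsection{Generic curves}\label{gen}
Cf.\ \cite[2.5 and 2.6]{LMR}. Let $X_s$ be the union of the strata of dimension at most $s$; it is a closed subvariety. Let $c$ be smooth, and let $s$ be the least integer such that $c$ maps a neighborhood of $0$ into $X_s$. Then $c$ is \emph{normally nonflat} at $0$ if $f\circ c$ has nonzero Taylor series at $0$ for some polynomial $f$ vanishing on $X_{s-1}$. By the \L ojasiewicz inequality, this means that $\on{dist}(c(t),X_{s-1})\ge|t|^k$ for some $k$ and all small $t$. In this form the condition is seen to survive the operations used in \cite[3.3]{LMR}: discarding the factor $V^G$, substituting $\pm t^q$ for $t$, passing to $t^{-a}\cdot c(t)$ when this is smooth, and passing to a slice.

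Let $\mathcal C$ be $C^\infty$ or a Denjoy--Carleman class $C^M$, with $M$ logarithmically convex and derivation closed. We need only that $\mathcal C$ contains the real analytic functions and is stable under composition and division by $t$.

\begin{theorem}\label{uniform}
Let $c:(\R,0)\to X$ be a germ of class $\mathcal C$ which is normally nonflat at $0$. Then $c(t^N)$ has a local lift of class $\mathcal C$, where $N$ is a product of at most $\ell(\rho)$ integers between $1$ and $e$. Consequently, for
\[
N_0=\on{lcm}(1,\dots,e)^{\ell(\rho)},
\]
both germs $c(\pm t^{N_0})$ have lifts of class $\mathcal C$, for every such $c$.
\end{theorem}

\begin{demo}{Proof}
We follow the algorithm of \cite[3.3]{LMR}, but remove the whole order of vanishing in one step. We use induction on $\ell(\rho)$ and may assume $V^G=\{0\}$. If $c$ vanishes near $0$, take $N=1$ and the zero lift. Otherwise $\min_j\on{ord}_0(c_j)/d_j$ is finite, by \ref{gen}. Write it as $a/q$ in lowest terms. Then $\tilde c(t)=t^{-a}\cdot c(t^q)$ is a germ of class $\mathcal C$ in $X$, and $x=\tilde c(0)\neq0$. If $x_j\ne0$, then $q\on{ord}_0(c_j)=ad_j$, so $q\mid d_j$. Hence $q\le e$.

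Choose $v\in\cM_x$ and put $b=\Psi\circ\tilde c$. By lemma \ref{mono} and induction, $b(t^{N'})$ has a lift $\bar b$ of class $\mathcal C$, where $N'$ is a product of at most $\ell(\rho)-1$ integers between $1$ and $e$. We have $\bar b(0)=0$. By \ref{slice}, $t^{aN'}(v+\bar b(t))$ is a lift of $c(t^{qN'})$ near $0$.

Finally, $N=qN'$ divides $N_0$, and the same argument applies to $c(-t)$.
\qed\end{demo}

\begin{remark}
The proof also works for holomorphic germs. The curve in theorem \ref{sharp}(1) requires $N\ge e$, so the bound $N\le e^{\ell(\rho)}$ is attained when $\ell(\rho)=1$. We do not claim that it is optimal in general. For algebraic arcs, the existence of some $N$ is a form of semistable reduction; see \cite{BIS} for a general version.
\end{remark}

\section{Mappings in several variables}\label{secBV}

\begin{theorem}
Let $\Omega=[0,1]^m$, let $f:\Omega\to X$ be $C^{d-1,1}$, and put $A=\max_{j,\,|\gamma|\le d}\|\partial^\gamma f_j\|_{L^\infty}^{1/d_j}$. With $C=C(\rho,m)$ we have:
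\begin{enumerate}
\item There is a lift $\bar f:\Omega\to\cM$ of class $BV$ with total variation at most $CA$.
\item If $G$ is finite, the distributional gradient of any continuous lift of $f$ on an open subset of $(0,1)^m$ lies in weak $L^p$, with quasinorm at most $CA$.
\end{enumerate}
\end{theorem}

\begin{demo}{Proof}
(1) We average over a family of selections, as D\'avila and Ignat did for mappings into the circle \cite{DI}. The selections are gradients of the support functions of the orbits (the max filters of \cite{CIMP}). For $x\in X$ and $a\in V$ put
\[
h_x(a)=\max\{\on{Re}\langle a,w\rangle:w\in\cM_x\}.
\]
This function is convex in $a$ and semialgebraic in $(x,a)$. For each $x$ the gradient $\nabla h_x(a)$ exists for almost all $a$. It is then the unique maximizer, so it belongs to $\cM_x$.

Let $Q$ be a cube of volume $1$ in the real vector space $V$. By \ref{KN}, $|h_x-h_{x'}|\le C\delta(x,x')$ on $Q$. The restrictions of the functions $h_x-h_{x'}$ to lines form a semialgebraic family. So the number of their intervals of monotonicity is uniformly bounded. Integrating along lines parallel to the edges of $Q$, we get
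\[
\int_Q|\nabla h_x(a)-\nabla h_{x'}(a)|\,da\le C\,\delta(x,x').
\]

By Fubini's theorem, for almost all $a$ the bounded measurable mapping $\bar f_a(t)=\nabla h_{f(t)}(a)$ is defined for almost all $t$. At the remaining $t$ choose any value in $\cM_{f(t)}$. Let $\mathbf e_1,\dots,\mathbf e_m$ be the standard basis of $\R^m$, and put
\[
W_k(a)=k\sum_{i=1}^m\int_{\Omega\cap(\Omega-\mathbf e_i/k)}|\bar f_a(t+\mathbf e_i/k)-\bar f_a(t)|\,dt.
\]
By theorem \ref{estimate}, the restriction $c$ of $f$ to any line parallel to an axis satisfies $\int_0^1s_c\le CA$. Together with lemma \ref{length}, this gives $\int_QW_k\le CA$ for all $k$. By Fatou's lemma, $\liminf_kW_k(a)\le CA$ for some $a$. Lower semicontinuity of the total variation shows that $\bar f=\bar f_a$ has variation at most $CA$.

(2) By \eqref{dom}, the lift is locally absolutely continuous on each line parallel to an axis, with derivative bounded by the speed of $f$ along that line. Apply theorem \ref{estimate} on each line, and integrate the distribution functions over the remaining variables.
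\qed\end{demo}

\end{document}
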